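\documentclass{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\E{{\mathbb E}}
\newcommand\dbar{\bar\partial}
\renewcommand\O{\Omega}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}

\begin{document}

\title[The size of corona solutions]
{Bezout equations, Hankel matrices, and the size of corona solutions
in multiply connected domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that the corona theorem holds in an $n$-connected plane
domain with a bound that grows more slowly than every iterated
logarithm of $n$, whatever the shape of the domain.  The same method
shows that corona data in an arbitrary bounded plane domain admit
holomorphic solutions that grow more slowly than every iterated
logarithm of the reciprocal of the distance to the boundary.
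\end{abstract}

\maketitle

\section{Introduction}
\label{intro}
Let $f_1,\dots,f_m$ be holomorphic functions on a simply connected
plane domain $\O$, and suppose that
\begin{equation}
0<\delta\le\max_i|f_i(z)|\le1\qquad\text{for }z\in\O.
\label{data}
\end{equation}
Carleson's corona theorem \cite{Car} says that the equation
\begin{equation}
f_1g_1+\dots+f_mg_m=1
\label{bez}
\end{equation}
has a holomorphic solution bounded by a constant that depends only on
$m$ and $\delta$.  The subject of this paper is the price that has to
be paid when $\O$ has holes.  Write $L(x)=1+\log^*x$, where $\log^*x$
is the number of times the logarithm must be applied to $x$ to reach a
number no greater than one.  I shall prove in \S\ref{sec5} that, in
every $n$-connected plane domain, (\ref{bez}) has a holomorphic
solution with
$$|g_i|\le\exp\left(C\,L(n)^3\right),$$
where $C$ depends only on $m$ and $\delta$.  This bound is eventually
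smaller than $\log\log\cdots\log n$ for any fixed number of logarithms.
In \S\ref{sec6} the hypothesis of finite connectivity is dropped.  In
{\it every\/} bounded plane domain there is a holomorphic solution with
$$|g_i(z)|\le\exp\left(C\,L\!\left(
\frac{\operatorname{diam}\O}{\operatorname{dist}(z,b\O)}\right)^4\right).$$

Bell \cite{Bell} showed that the Ahlfors maps, the Carath\'eodory
metric, and the Bergman kernel of a multiply connected domain are given
by formulas much like those of the disc, built from two bounded
holomorphic functions however large $n$ may be.  The connectivity is
hidden in rational functions that depend on the domain.  The corona
problem is the classical quantitative test of how much the connectivity
matters to bounded functions.  Alling \cite{All} and Stout \cite{St}
extended Carleson's theorem to finitely connected domains.  Gamelin
\cite{Gam} proved that there is a bound depending only on $m$, $\delta$,
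and $n$, and that the corona theorem holds in all plane domains exactly
when this bound can be taken independent of $n$.  On Riemann surfaces
the theorem fails, by an example of Cole \cite{GamJ}.  The published
positive results for infinitely connected domains place restrictions on
the boundary; see Behrens \cite{Beh}, Jones and Marshall \cite{JM},
Garnett and Jones \cite{GJ}, and \cite{Han,New,EG}.  With no such
restriction, H\"ormander's method \cite{Hor} yields solutions that grow
like a negative power of the distance to the boundary, and I know of no
published bound that is even logarithmic in $n$.  The results here do
not give a bound independent of $n$, and so they do not settle the
corona problem in the plane.  They show that any failure must be
extraordinarily slow.

The proof has two parts.  In \S\ref{sec3} it is shown that, as seen by
a test function, each $f_i$ takes only about $L(n)$ values in any disc,
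apart from errors that can be summed over all positions and scales.  In
\S\ref{sec4} the local solutions $1/f_i$ are pieced together along level
curves that avoid these values.  The use of duality is standard in the
subject.  The use of a convex function of local averages to sum errors
over scales comes from martingale theory (see \cite{ASW} for $L^1$
estimates of this kind), and the idea of counting values by the rank of
a Hankel matrix goes back to Prony and Kronecker.

\section{The dual problem}
\label{sec2}
We may assume that $m\ge2$ and, after scaling, that
$\delta\le\max|f_i|\le\frac12$ on $\O\subsetneq\C$.  Set $f=0$ off $\O$.
The letter $C$ and the sign $\lesssim$ involve constants depending only
on $m$ and $\delta$.  Integrals are taken with respect to area unless
another measure is shown, $\Delta(x,t)$ is the disc with center $x$ and
radius $t$, and $d(z)$ is the distance from $z$ to $\C-\O$.  A {\it
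solution\/} always means a holomorphic solution of (\ref{bez}).

Write $f\cdot g=\sum f_ig_i$ and $g^0=\bar f/|f|^2$.  To a function
$\psi\in C_c^\infty(\O,\C^m)$ we associate
$$\ell(\psi)=\int g^0\cdot\dbar\psi\qquad\text{and}\qquad
\phi=(\phi_{ik}),\quad\phi_{ik}=f_i\psi_k-f_k\psi_i.$$
Whenever $f\cdot g=f\cdot g'=1$, we have
\begin{equation}
(g'-g)\cdot\psi=\sum_{i,k}g_ig_k'\,\phi_{ik},\qquad
(g'-g)\cdot\dbar\psi=\sum_{i,k}g_ig_k'\,\dbar\phi_{ik}.
\label{kos}
\end{equation}
If there is a solution $g$ bounded by a constant $M$ near the support
of $\psi$, then $\int g\cdot\dbar\psi=0$, and hence
\begin{equation}
|\ell(\psi)|\lesssim M\int|\dbar\phi|.
\label{easy}
\end{equation}

We need a converse.  Let $U\subset\O$ be open, and let $M$ and $h$ be
positive continuous functions on $U$ with $h\le d/2$.  Suppose that no
solution on $U$ satisfies $|g_i|\le M$.  The functions $f\cdot g$, with
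$g$ holomorphic on $U$ and $|g_i|\le M$, form a compact convex balanced
set that does not contain $1$.  Hence there is a measure $\sigma$ with
compact support in $U$ such that $\int d\sigma=1$ and
$|\int f\cdot g\,d\sigma|<1$ for all such $g$.  By a normal families
argument, $|\int f\cdot g\,d\sigma|\le1$ still holds when $|g_i|\le M$
is required only on a sufficiently large compact subset of $U$.  The
Hahn--Banach theorem now gives measures $\eta_i$ on that subset such
that $f_i\sigma-\eta_i$ annihilates the holomorphic functions on $U$,
and such that $\mu=\sum|\eta_i|$ satisfies $\int M\,d\mu\le1$.

Smooth $\sigma$ and $\eta_i$ by replacing the unit mass at each point
$\zeta$ with a fixed smooth radial probability density, scaled to have
support in $\Delta(\zeta,h(\zeta))$.  By the mean value property,
$f_i\sigma-\eta_i$ still annihilates the holomorphic functions on $\O$.
Its Cauchy transform $\psi_i$ therefore vanishes near $\infty$ and near
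each point of $\C-\O$.  Since $\dbar\psi_i=f_i\sigma-\eta_i$, we have
$\ell(\psi)=1-\int g^0\cdot\eta$ and
$\dbar\phi_{ik}=f_k\eta_i-f_i\eta_k$.  Together with Cauchy's estimate
for $f'$, this proves the following.

\begin{lem}
\label{dual}
If no solution on $U$ satisfies $|g_i|\le M$, then there are
$\psi\in C_c^\infty(\O,\C^m)$ and a positive measure $\mu$ with compact
support in $U$ such that
$$\int M\,d\mu\le1,\qquad|\ell(\psi)-1|\lesssim\|\mu\|.$$
Each $\dbar\phi_{ik}$ has the form $\int a_\zeta\,d\mu(\zeta)$, where
$a_\zeta$ is supported in $\Delta(\zeta,h(\zeta))$,
$|a_\zeta|\lesssim h(\zeta)^{-2}$, and
$|\nabla a_\zeta|\lesssim h(\zeta)^{-3}$.  In particular,
$\int|\dbar\phi|\lesssim\|\mu\|$.
\end{lem}

In the next two sections, $\psi$, $\mu$, and $h$ are as in this lemma.
Our aim is an upper bound for $|\ell(\psi)|$.

\section{How many values does a function take in a disc?}
\label{sec3}
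Let $s_1(A)\ge s_2(A)\ge\cdots$ denote the singular values of a compact
operator $A$.  We use two facts from \cite[Chapter II]{GK}.  The number
$s_{r+1}(A)$ is the distance in operator norm from $A$ to the operators
of rank at most $r$.  The sum $\|A\|_{(r)}=s_1(A)+\dots+s_r(A)$ is the
maximum of $\sum_{a\le r}|\langle Ax_a,y_a\rangle|$ over orthonormal
systems $(x_a)$ and $(y_a)$ (Ky Fan's principle), and is therefore a
norm.  We write $\|A\|_1$ for the trace norm and $|A|$ for the
Hilbert--Schmidt norm.

Fix one of the functions $u=f_l$ and one of the components $\phi_{ik}$,
and form the infinite Hankel matrix
$$\Psi=\left(u^{a+b}\phi_{ik}\right)_{a,b\ge0},$$
which has rank at most one at each point.  Let $P_t$ denote the Poisson
kernel $\frac{t}{2\pi}(t^2+|z|^2)^{-3/2}$, and also convolution with it,
so that $P_sP_t=P_{s+t}$.  We are going to show that
$$H(x,t)=P_t\dbar\Psi(x)$$
is, on the average, very close to a matrix of small rank.  Note that
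$\dbar\Psi=\int A_\zeta\,d\mu$ with $A_\zeta=(u^{a+b})a_\zeta$.
Translation by $y$ changes $A_\zeta$ by at most
$C\min(1,|y|/h(\zeta))$ in $L^1$, and so
\begin{equation}
\int\|A_\zeta-P_tA_\zeta\|_1\lesssim\min(1,t/h(\zeta))^{1/2}.
\label{smooth}
\end{equation}

For a function $V$ with values in a Hilbert space, put
$$\omega(V)=\omega(V;x,t)=\inf_{A,B}\ t^{-3}\int_{\Delta(x,4t)}|V(z)-A-Bz|.$$
Take $A$ and $B$ nearly optimal.  In each of the discs
$\Delta(x\pm2t,t)$, choose a point at which $|V-A-Bz|$ does not exceed
its mean over that disc.  If $\mathcal I$ denotes interpolation by a
polynomial of degree one in $z$ at these points $z_1,z_2$, then
\begin{equation}
t^{-3}\int_{\Delta(x,4t)}|V-\mathcal IV|\lesssim\omega(V).
\label{interp}
\end{equation}
Apply this to $V=X-\Sigma B$, where $X$ is a matrix function of rank at
most one, $\Sigma$ is a scalar function, and $B$ is a constant matrix.
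Since $X-\mathcal IX$ has rank at most three at each point, we have
$s_4(B)|\Sigma-\mathcal I\Sigma|\le|V-\mathcal IV|$.  Thus
\begin{equation}
s_4(B)\,\omega(\Sigma)\lesssim\omega(X-\Sigma B).
\label{rank}
\end{equation}

Next we estimate $\omega(V)$ when $V$ is the Cauchy transform of a
compactly supported measure.  Normalize so that $x=0$ and $t=1$.  The
orthogonal projection onto the span of $1$ and $z$ is bounded in
$L^1$ and $L^\infty$ of $\Delta(0,4)$.  Hence
$\omega(V)\le|\int\langle V,b\rangle|$ for some $b$ supported in that
disc, bounded by $C$, and orthogonal to $1$ and $z$.  Moving the Cauchy
transform to $b$, we obtain
\begin{equation}
\omega(V)\le\left|\int\langle\dbar V,\theta\rangle\right|,\quad
\text{where}\quad
|\theta(z)|+\sup_{|y|\le1}\frac{|\theta(z+y)-\theta(z)|}{|y|^{1/2}}
\lesssim(1+|z|)^{-3}.
\label{test}
\end{equation}
Such a function satisfies $|\theta-P_s\theta|\lesssim s^{1/2}P_1$ for
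$s\le1$.  For smooth $V$ we may insert the expansion
$I=P_{1/2}+\sum_{k\ge2}(I-P_{2^{-k}})P_{2^{-k}}$ in front of $\dbar V$
to get
$$\omega(V)\lesssim\sum_{k\ge1}2^{-k/2}\int P_1\,|P_{2^{-k}}\dbar V|.$$
It is convenient to read this as an expectation.  For general $(x,t)$,
choose $k\ge1$ with probability proportional to $2^{-k/2}$, set
$t'=2^{-k}t$, and choose $x'$ with density $P_{t-t'}(x-x')$.  The
kernels $P_{t-t'}$, $P_t$, and $P_{2t}$ are comparable, so
\begin{equation}
\omega(V;x,t)+P_t[\omega(V;\cdot,t)](x)\lesssim\E\,|P_{t'}\dbar V(x')|.
\label{expect}
\end{equation}
In the other direction,
\begin{equation}
|P_t\dbar V(x)|\lesssim P_t[\omega(V;\cdot,t)](x).
\label{back}
\end{equation}
To see this, let $\beta_t$ be a standard mollifier supported in
$\Delta(0,t)$, and write $P_t(x-z)$ as the integral in $y$ of
$P_t(x-z)\beta_t(z-y)$.  The gradient in $z$ of this product is at most
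$Ct^{-3}P_t(x-y)$.  Now subtract $A+Bz$ from $V$ on $\Delta(y,t)$ and
integrate by parts.

Fix $(x,t)$ and write $H=H(x,t)$ and $H'=H(x',t')$, so that $\E H'=H$.
For $0<\epsilon\le1$, define
$$\|A\|_{(r,\epsilon)}=\|A\|_{(r-1)}+\|A\|_{(r)}
+\left(\epsilon^2s_r(A)^2+s_{r+1}(A)^2\right)^{1/2}.$$
Writing the square root as a supremum of linear forms displays this as
a supremum of sums $\sum c_as_a(A)$ with $c_1\ge c_2\ge\dots\ge0$.  By
Ky Fan's principle it is a norm, and it does not increase if each
$s_a(A)$ is replaced by $|\langle Ax_a,y_a\rangle|$ for orthonormal
systems $(x_a)$, $(y_a)$.  For an integer $R$ to be chosen below, put
$$\mathcal N(A)=\sum_{r=1}^R\Big(\|A\|_{(r)}+
\sum_{p\ge0}\frac{\|A\|_{(r,2^{-p})}}{(p+1)^2}\Big),\qquad
D=D(x,t)=\E\,\mathcal N(H')-\mathcal N(H).$$
Each of the norms contributes a nonnegative amount to $D$, and
$\mathcal N(A)\lesssim R\|A\|_1$.  The numbers
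$n_j=\int\mathcal N(H(\cdot,2^{-j}))$ increase with $j$ and are at most
$\int\mathcal N(\dbar\Psi)$, while $\int D(\cdot,2^{-j})$ is the
expected value of $n_{j+k}-n_j$.  The sum over $j$ telescopes, and
(\ref{smooth}) yields
\begin{equation}
\sum_{2^{-j}\le t}\int D(\cdot,2^{-j})\lesssim R\int\min(1,t/h)^{1/2}\,d\mu.
\label{sumD}
\end{equation}

Choose orthonormal singular vectors with $Hx_a=s_ay_a$, where
$s_a=s_a(H)$, and write $H'_{ab}=\langle H'x_b,y_a\rangle$.  We use the
following remark.  If a random vector $w'$ has mean $w\ne0$ and
$\E|w'|\le|w|+\gamma$, then its component $w^\perp$ orthogonal to $w$
satisfies
$$\E|w^\perp|\le\sqrt{2|w|\gamma}+\gamma,$$
because $(\E|w'|)^2\ge|w|^2+(\E|w^\perp|)^2$ by Minkowski's inequality.

Let $a\le R$ and $b>a$, and suppose $s_{a+1}>0$.  Rotating $x_a$ in the
span of $x_a$ and $x_b$ gives
$\|H'\|_{(a)}\ge\sum_{c<a}|H'_{cc}|+|(H'_{aa},H'_{ab})|$.  Since
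$\E|H'_{cc}|\ge s_c$, the remark applies to $w'=(H'_{aa},H'_{ab})$ with
$\gamma=D$.  The same holds for the transposed entry, and so
\begin{equation}
\E|H'_{ab}|+\E|H'_{ba}|\lesssim\sqrt{s_aD}+D.
\label{off}
\end{equation}
Next choose $\epsilon=2^{-p}$ with
$\epsilon s_a\le s_{a+1}<2\epsilon s_a$.  The norm
$\|\cdot\|_{(a,\epsilon)}$ shows in the same way that the remark applies
to $w'=(\epsilon H'_{aa},H'_{a+1,a+1})$ with $\gamma=(p+1)^2D$.  Hence
\begin{equation}
\E\left|\frac{H'_{aa}}{s_a}-\frac{H'_{a+1,a+1}}{s_{a+1}}\right|
\lesssim\sqrt{\frac{\gamma}{s_{a+1}}}+\frac{\gamma}{s_{a+1}}.
\label{diag}
\end{equation}

Now suppose $r+3\le R$ and $s_{r+3}>0$.  Let $X$ be the four by four
matrix with entries $\langle\Psi x_b,y_a\rangle/\sqrt{s_as_b}$ for
$r\le a,b\le r+3$, and let $\Sigma$ be its first entry.  Then $X$ has
rank at most one and $P_t\dbar\Sigma(x)=1$.  Apply (\ref{back}),
(\ref{rank}), and (\ref{expect}) in turn, followed by (\ref{off}) and
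(\ref{diag}).  The result is
$$1\lesssim P_t[\omega(X-\Sigma I;\cdot,t)](x)\lesssim\sqrt\xi+\xi,
\qquad\xi=\frac{D\log^2(2+s_r/s_{r+3})}{s_{r+3}}.$$
We have arrived at the main inequality of the paper,
\begin{equation}
s_{r+3}\lesssim D\log^2(2+s_r/s_{r+3}).
\label{key}
\end{equation}
Its constant does not depend on $r$ or $R$.

Given $T\ge1$, put $\tilde D=D+s_5/T$.  If $\tilde D>0$, the ratios
$\alpha_r=s_r/\tilde D$ satisfy $\alpha_5\le T$ and, by (\ref{key}),
$\alpha_{r+3}\le C\log^2(2+\alpha_r)$.  Two steps of this recursion
replace a large number by one smaller than its logarithm.  We may
therefore fix $R\lesssim L(T)$, $R\ge5$, depending only on $T$, so that
$s_R\lesssim\tilde D$ at every $(x,t)$.

It remains to turn small rank into a statement about the values of $u$.
If $\xi$ and $\eta$ are unit vectors orthogonal to $x_1,\dots,x_{R-1}$
and to $y_1,\dots,y_{R-1}$ respectively, then Ky Fan's principle gives
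$\E|\langle H'\xi,\eta\rangle|\le s_R+D\lesssim\tilde D$.  By counting
dimensions, we find polynomials $F_1$ and $F_2$, of degrees less than
$R$ and $3R$, such that the coefficient vector of $F_1$ can serve as
$\xi$, and the conjugated coefficient vectors of $F_2$, $wF_2$, and
$w^2F_2$ can all serve as $\eta$.  By (\ref{expect}), the function
$V=(1,u,u^2)F_1(u)F_2(u)\phi_{ik}$ has $\omega(V)\lesssim\tilde D$.  Let
$z_1,z_2$ be the points in (\ref{interp}).  The combination
$$(u-u(z_1))(u-u(z_2))F_1(u)F_2(u)\phi_{ik}$$
of the components of $V$ vanishes at both points, so the integral of its
modulus over $\Delta(x,4t)$ is at most $Ct^3\tilde D$.

A polynomial $F=c\prod(w-a)$ of degree at most $k$ whose coefficient
vector has norm one satisfies $1\le2^k|c|\prod\max(1,|a|)$, and hence
\begin{equation}
|F(w)|\ge8^{-k}\prod_{|a|\le3/4}|w-a|\qquad\text{for }|w|\le\tfrac12.
\label{mahler}
\end{equation}
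Thus there is a monic polynomial $q$ of degree at most $4R$, with its
zeroes in $|w|\le\frac34$, such that
$$\frac1t\int_{\Delta(x,4t)}|q(u)\phi_{ik}|\le C^R\,t^2\tilde D(x,t).$$

By a {\it square of level\/} $j$ we mean a closed square with sides
parallel to the axes, side length $2t$, and center in
$t(\mathbb Z+i\mathbb Z)$, where $t=2^{-j}$.  For such a square, use the
last inequality at a point $x$ of the concentric square of side $t$ at
which $\tilde D$ is at most its mean over that smaller square.  Multiply
together the polynomials obtained for the different $\phi_{ik}$, and
include one more linear factor to secure property (i) below.  Finally,
let $\sigma_j$ be the sum of the integrals $\int s_5(H(\cdot,2^{-j}))$
over all choices of $u$ and $\phi_{ik}$.  In view of (\ref{sumD}), we
have proved the next lemma.

\begin{lem}
\label{values}
Given $T\ge1$, there is an integer $N\lesssim L(T)$, and for each square
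$Q$ there are monic polynomials $q_Q^1,\dots,q_Q^m$ of degree at most
$N$ with zeroes in $|w|\le\frac34$, having the following properties.
\begin{enumerate}
\item[(i)] If $Q$ meets $\O$, then $q_Q^l$ vanishes at a point of
$f_l(Q\cap\O)$.
\item[(ii)] Put $W_Q=\sum_l|q^l_Q(f_l)|$ and $e_Q=2^j\int_QW_Q|\phi|$,
where $j$ is the level of $Q$.  If $\mathcal J$ is a set of levels and
$t=\sup_{j\in\mathcal J}2^{-j}\le\infty$, then the sum of $e_Q$ over all
squares with level in $\mathcal J$ is at most
$$C^N\Big(\int\min(1,t/h)^{1/2}\,d\mu+\frac1T\sum_{j\in\mathcal J}\sigma_j\Big).$$
\end{enumerate}
\end{lem}

\section{Moving the cuts}
\label{sec4}
For $\tau\in(\delta/2,\delta)^m$ there is an obvious discontinuous
function $g^\tau$ with $f\cdot g^\tau=1$.  At each point of $\O$, find
the first $i$ with $|f_i|>\tau_i$, set $g^\tau_i=1/f_i$, and set the
other components equal to zero.  We shall let $\tau$ depend on position
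and scale.

Let $\varphi_Q$ be the product of two one-dimensional tent functions,
supported in the square $Q$ and equal to one at its center.  The
functions of one level sum to one.  Each is a positive combination of
nine functions of the next level, and the coefficients with which a
given function occurs in these combinations sum to one.  Start at a
level $j_0$ and expand repeatedly, without collecting terms.  This
produces a family of trees.  A vertex $v$ carries a square $Q$ and a
function $\varphi_v=c_v\varphi_Q$ that is the sum of the functions of
its children.  The numbers $c_v$ belonging to the same square sum to
one.  We write $\hat v$ for the parent of $v$.  We suppose that
polynomials have been attached to each square by Lemma~\ref{values},
possibly with $T$ depending on the level, and we put $q_v^l=q_Q^l$,
$W_v=W_Q$, and $e_v=c_ve_Q$.

A {\it cut of width\/} $\lambda$ at $v$ is a list of intervals
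$J^1,\dots,J^m\subset(\delta/2,\delta)$ of length $\lambda$ such that
$J^l$ is at distance at least $\lambda$ from the moduli of the zeroes of
$q_v^l$.  Given a cut, let $\tau_v$ be the list of midpoints and define
$$S_v=-\int(g^{\tau_v}\cdot\psi)\,\dbar\varphi_v.$$
Let $S^j$ be the sum of $S_v$ over the vertices of level $j$.  Clearly
\begin{equation}
|S^{j_0}|\lesssim2^{j_0}\int|\psi|.
\label{top}
\end{equation}
Suppose, on the other hand, that the cuts at level $j$ have width
$\lambda$ and that $2^{-j}/\lambda$ is small enough in terms of the
support of $\psi$.  By property (i), $g^{\tau_v}$ is then holomorphic on
the square of $v$ whenever that square meets the support of $\psi$.
Hence $S_v=\int\varphi_v\,g^{\tau_v}\cdot\dbar\psi$, and (\ref{kos}) gives
\begin{equation}
|S^j-\ell(\psi)|\lesssim\|\mu\|.
\label{bottom}
\end{equation}
The problem is thus to pass from coarse levels to fine ones without
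changing $S^j$ too much.

Fix a vertex $o$ with a cut of width $\lambda$, and consider its
descendants down to some fixed level.  Suppose that all the polynomials
in this finite tree have degree at most $N$.  Put
$$\rho=\lambda(10N)^{-N-1},\qquad\kappa=(\rho/8)^N,$$
and let $K$ stand for any quantity bounded by $\rho^{-CN}$.

We need a form of Hermite interpolation.  Let $q$ be one of our
polynomials, and let $G$ be a function on $\C$ that is bounded by $K$
and holomorphic within distance $\rho$ of the zeroes of $q$.  Then there
is a polynomial $G^\sharp$, the moduli of whose coefficients sum to at
most $K$, such that
\begin{equation}
|G(w)-G^\sharp(w)|\le K|q(w)|\qquad\text{for }|w|\le1.
\label{hermite}
\end{equation}
Indeed, let $\Gamma$ be the boundary of the $\rho/2$-neighborhood of the
zeroes, and put
$$G^\sharp(w)=\frac1{2\pi i}\int_\Gamma\frac{G(\zeta)}{q(\zeta)}\,
\frac{q(\zeta)-q(w)}{\zeta-w}\,d\zeta.$$
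Within $\rho/4$ of the zeroes, (\ref{hermite}) follows from Cauchy's
formula.  Elsewhere it holds because $|q|\ge(\rho/4)^N$.

The cuts are constructed one coordinate at a time.  Fix $l$, write
$u=f_l$, and drop the superscript $l$.  Let $\Phi$ be the
$\ell^2$-valued function with components $q_o(u)f^\alpha\phi_{ik}$,
where $\alpha$ runs over all multi-indices and $(i,k)$ over all pairs.
For $F$ in the Hardy space $H^2$ of the unit disc, define
$$H_vF=\int\varphi_vF(u)\,\dbar\Phi=-\int F(u)\,\Phi\,\dbar\varphi_v.$$
The operator $H_v$ is the sum of the operators of the children of $v$.
It is an integral of operators of rank one, so for the vertices of any
one level of our tree,
\begin{equation}
\sum\|H_v\|_1\lesssim B:=\int\varphi_oW_o|\dbar\phi|.
\label{mass}
\end{equation}
Also, $|H_v(wF)|\le|H_vF|$, since the components of $u\Phi$ are among
those of $\Phi$.  For $v\ne o$, put
$e_v'=\int W_{\hat v}|\phi||\nabla\varphi_v|$.  The sum of $e'_v$ over
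the children of a vertex $\hat v$ is at most $Ce_{\hat v}$.  The
multiples of $q_{\hat v}$ form a subspace of $H^2$ of codimension at
most $N$, on which $|F(u)|\le C^N\|F\|\,|q_{\hat v}(u)|$ by the maximum
principle.  Therefore
\begin{equation}
s_{N+1}(H_v)\le Ke'_v.
\label{last}
\end{equation}

For each $r=1,\dots,N$, we now attach a polynomial $F_r$ to every vertex
$v\ne o$.  To {\it renew\/} $F_r$ at $v$ means to choose it of degree at
most $r$, of norm one, and orthogonal to the first $r$ right singular
vectors of $H_v$.  We renew every $F_r$ at the children of $o$.  At a
later vertex $v$, let $\Pi_r$ be the projection onto the right singular
vectors of $H_v$ whose singular values exceed $2s_{r+1}(H_v)$.  If the
polynomial $F_r$ of the parent satisfies $\|\Pi_rF_r\|\le\kappa/4$, we
keep it.  If not, we renew it and call $v$ an {\it $r$-stop}.

We claim that
\begin{equation}
\sum_{r\text{-stops }v}s_r(H_v)\lesssim\kappa^{-2}B.
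\label{stops}
\end{equation}
Suppose $F_r$ is renewed at $p$.  Let $Y$ be the partial isometry of
rank $r$ taking the first $r$ right singular vectors of $H_p$ to the
left ones.  Then $YF_r=0$ and
$\|H_p\|_{(r)}=\operatorname{tr}Y^*H_p$.  Let $v$ be a descendant of
$p$ with singular system $H_vx_a=s_ay_a$, and put
$b_a=\frac12(|Yx_a|^2+|Y^*y_a|^2)$.  We have
$|\langle Yx_a,y_a\rangle|\le b_a$, $\sum b_a\le r$, and
$1-b_a\ge\frac12|\langle F_r,x_a\rangle|^2$.  Consequently
$$\|H_v\|_{(r)}-\operatorname{Re}\operatorname{tr}Y^*H_v
\ge\sum_{a\le r}(s_a-s_{r+1})(1-b_a)\ge\tfrac14s_r\|\Pi_rF_r\|^2.$$
Follow each branch below $p$ to its first $r$-stop, or to its end if it
has none.  The operators at the vertices so reached add up to $H_p$.
The sum of their norms $\|\cdot\|_{(r)}$ therefore exceeds
$\|H_p\|_{(r)}$ by at least $\kappa^2/64$ times the sum of $s_r(H_v)$
over the $r$-stops among them.  Summing over $p$ and using (\ref{mass})
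at the last level proves the claim.

Given an interval $J$ and at most $2N$ points, there is a subinterval of
length $|J|/10N$ at distance at least $|J|/10N$ from the points.  Fix a
rule for choosing it.  At each $v\ne o$, use this rule to form
$$J_0\supset J_1\supset\dots\supset J_{N+1},$$
where $J_0$ is the given interval at $o$, the interval $J_r$ avoids the
moduli of the zeroes of $F_r$ for $1\le r\le N$, and $J_{N+1}$ avoids
those of $q_vq_{\hat v}$.  The intervals $J_{N+1}$, one for each $l$,
form a cut of width $\rho$ at $v$.  By (\ref{mahler}),
$|F_r(w)|\ge\kappa$ when $|w|\in J_r$.

Let $\chi_v$ be the characteristic function of the annulus
$a<|w|\le b$, where $a\le b$ are the midpoints of the cuts for $u$ at
$v$ and $\hat v$.  Both boundary circles stay at distance at least
$\rho$ from the zeroes of $q_{\hat v}$.  Let $r$ be the least index
for which $F_r$ is renewed at $v$, or $r=N+1$ if there is none.  If
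$r=1$, put $F=1$.  If $r>1$, then $v$ and $\hat v$ have the same
interval $J_{r-1}$, which contains $a$ and $b$, and we put
$F=F_{r-1}-\Pi_{r-1}F_{r-1}$.  In either case $\|F\|\le1$,
$|H_vF|\le2s_r(H_v)$, and $|F|\ge\kappa/2$ on the annulus.  Apply
(\ref{hermite}) to $G=\chi_v/F$ and $q=q_{\hat v}$.  It gives
$$\left|\int\chi_v(u)\Phi\,\dbar\varphi_v\right|
\le|H_v(G^\sharp F)|+Ke_v'\le K\left(s_r(H_v)+e'_v\right).$$
We sum this over $v$, using (\ref{mass}) for the children of $o$,
(\ref{stops}) for the stops, and (\ref{last}) for the remaining
vertices, to obtain
\begin{equation}
\sum_{v\ne o}\left|\int\chi_v(u)\Phi\,\dbar\varphi_v\right|
\le K\Big(B+\sum_{v\ne o}e_v'\Big).
\label{flux}
\end{equation}

Now restore all $m$ coordinates.  The difference between $S_o$ and the
sum of $S_v$ over the last level of the tree is, by (\ref{kos}),
$$\sum_{v\ne o}\int(g^{\tau_v}-g^{\tau_{\hat v}})\cdot\psi\,\dbar\varphi_v
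=\sum_{v\ne o}\ \sum_{i\ne k}\int
g_i^{\tau_{\hat v}}g_k^{\tau_v}\phi_{ik}\,\dbar\varphi_v.$$
In a given term, let $l=\min(i,k)$.  The product
$g_i^{\tau_{\hat v}}g_k^{\tau_v}$ vanishes unless $|f_l|$ lies between
its old and new thresholds, and there $|q_o^l(f_l)|\ge\lambda^N$.  The
product can therefore be written as
$$\chi_v^l(f_l)\,q_o^l(f_l)\,G_1(f_1)\cdots G_m(f_m),$$
where each $G_p$ is bounded by $K$ and is holomorphic off the two
threshold circles for $f_p$.  Replace each $G_p$ by the polynomial given
by (\ref{hermite}) for $q^p_{\hat v}$.  This changes the integral by at
most $Ke_v'$, and what remains is at most $K$ times the corresponding
term on the left of (\ref{flux}).  We record the outcome.

\begin{lem}
\label{cuts}
Let a cut of width $\lambda$ be given at a vertex $o$, and let $j$ be a
later level.  Suppose the polynomials at $o$ and its descendants through
level $j$ have degree at most $N$.  Then the descendants can be given
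cuts of width $\rho=\lambda(10N)^{-N-1}$ so that
$$\Big|S_o-\sum_{v\text{ of level }j}S_v\Big|\le\rho^{-CN}
\Big(\int\varphi_oW_o|\dbar\phi|+\sum_{v\text{ of level }<j}e_v\Big),$$
where $v$ runs over $o$ and its descendants.
\end{lem}

\section{The finitely connected case}
\label{sec5}
Our problem is conformally invariant, and every $n$-connected domain is
equivalent to the complement in the sphere of $n$ disjoint horizontal
segments, some of which may be points.  Let $E$ be their union.  A
bounded solution extends over $\infty$, so we take $\O=\C-E$.  Let $S$
be the set of endpoints, let $r(z)$ be the distance from $z$ to $S$, and
put
$$\epsilon=\frac1{100n^3},\qquad U=\{z:d(z)>\epsilon r(z)\}.$$
We first find a solution on $U$, and then deal with the thin layer that
has been left out.

Let $\psi$ and $\mu$ be as in Lemma~\ref{dual}, with $M$ constant and
$h=\epsilon r/2$.  The set $S$ may involve any number of scales, but we
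claim that nevertheless
\begin{equation}
\sum_{j\in\mathbb Z}\sigma_j\lesssim n\|\mu\|.
\label{life}
\end{equation}
Return to the notation of \S\ref{sec3}.  For $a\in S$ and $t>0$, put
$$B_a=\int_{|\zeta-a|<t}\Big(\int A_\zeta\Big)d\mu(\zeta),\qquad
E_a(t)=\int\min\Big(\frac{|\zeta-a|}t,\frac t{|\zeta-a|}\Big)^{1/2}d\mu(\zeta).$$
Note that $\sum_jE_a(2^{-j})\lesssim\|\mu\|$, and that $A_\zeta$ is
supported within $|\zeta-a|/2$ of $\zeta$.  For
$\Sigma=1/(\pi(z-a))$, inequality (\ref{test}) gives
$\omega(\Psi-\Sigma B_a;a,t)\lesssim t^{-2}E_a(t)$, while
$\omega(\Sigma;a,t)$ is a positive constant times $t^{-2}$.  Hence
$s_4(B_a)\lesssim E_a(t)$ by (\ref{rank}).

Let $a(x)$ be a point of $S$ nearest to $x$.  We compare $H(x,t)$ with
$$\tilde H(x)=P_t(x-a(x))B_{a(x)}+\int_{r(\zeta)\ge t}A_\zeta(x)\,d\mu(\zeta).$$
The second term has rank at most one, so
$\int s_5(\tilde H)\lesssim\sum_aE_a(t)$.  Consider the contribution of
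a point $\zeta$ to $\int|H-\tilde H|$.  If $r(\zeta)\ge t$, it is
bounded by (\ref{smooth}), and the sum of these bounds over dyadic
$t\le r(\zeta)$ is at most $C\log(1/\epsilon)$.  If $r(\zeta)<t$,
integrate separately over each set $\{a(x)=a\}$.  When $|\zeta-a|<t$,
the smoothness of $P_t$ gives the bound $C|\zeta-a|/t$.  When
$|\zeta-a|\ge t$, every $x$ in the set has
$|x-\zeta|\ge(|\zeta-a|-t)/2$, and the decay of $P_t$ gives the bound
$Ct/|\zeta-a|$.  Summing over $a$ and dyadic $t$ proves (\ref{life}).

Apply Lemma~\ref{values} with $T=n$.  It gives $N\lesssim L(n)$ and
$\sum_Qe_Q\le C^N\|\mu\|$.  Choose cuts of width $\delta/20N$ at a level
$j_0$ and apply Lemma~\ref{cuts} to each vertex of that level.  Letting
$j_0\to-\infty$ and $j\to\infty$, we find from (\ref{top}) and
(\ref{bottom}) that
$$|\ell(\psi)|\le\exp(CN^3)\|\mu\|.$$
Since $\|\mu\|\le1/M$, this contradicts Lemma~\ref{dual} if
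$M=\exp(CL(n)^3)$ with $C$ large.  So there is a solution on $U$
bounded by this $M$.

To pass from $U$ to $\O$, we need the inequality
\begin{equation}
\int_Z\frac{|\phi|}{\epsilon r}\lesssim\int|\dbar\phi|,\qquad
Z=\{z\in\O:d(z)\le4\epsilon r(z)\},
\label{hardy}
\end{equation}
for arbitrary $\phi\in C_c^\infty(\O)$.  For $z\in Z$, the nearest point
of $E$ lies directly above or below $z$.  Let $z^*$ be the reflection of
$z$ in the slit containing it.  The slits meet $\Delta(z,r(z))$ in full
horizontal chords.  Let $G_z$ be the component of
$\Delta(z,r(z)/4)-E$ containing $z$.  Multiply $\phi$ by the
characteristic function of $G_z$ and by a cutoff supported in
$\Delta(z,r(z)/4)$ and equal to one on $\Delta(z,r(z)/8)$.  The product
is smooth and vanishes at $z^*$.  Subtracting its Cauchy--Pompeiu
formulas at $z$ and $z^*$ gives
$$|\phi(z)|\lesssim\int_{G_z}\frac{d(z)\,|\dbar\phi(\zeta)|}{|z-\zeta||z^*-\zeta|}
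+\frac{d(z)}{r(z)^3}\int_{G_z}|\phi(\zeta)|.$$
Divide by $\epsilon r(z)$ and integrate over $z\in Z$ with $\zeta$ held
fixed.  Here $r(z)$ is comparable to $r(\zeta)$.

If $\zeta\in G_z$, the slit used for the reflection is the first one
directly above or directly below $\zeta$, since an intervening slit
would either separate $\zeta$ from $z$ or be closer to $z$.  Thus $z$ is
confined to two horizontal strips of width $y=C\epsilon r(\zeta)$.
Since $|z^*-\zeta|\ge\max(d(z),|z-\zeta|)$, the kernel in the first term
is at most $\min(|z-\zeta|^{-1},y|z-\zeta|^{-2})$, whose integral over
such a strip is at most $Cy$.  The first term therefore contributes at
most $C\int|\dbar\phi|$.  The second contributes at most
$C\epsilon\int_{Z'}|\phi|/r$, where $Z'=\{d\le r/2\}$.

Divide $Z'$ into at most $2n^2$ parts according to the nearest slit and
the nearest point of $S$.  For one such part, let $a$ be the point of
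the slit closest to that point of $S$, and let $b$ be the end of the
slit farther from $a$.  On this part $|\zeta-a|\le3r(\zeta)\le12|b-a|$.
Normalize so that $a=0$ and $b=1$.  The function
$\sqrt{\zeta(\zeta-1)}$ is holomorphic on $\O$, and the Cauchy--Pompeiu
formula for its product with $\phi$ yields
$$\int_{|\zeta|\le12}\frac{|\phi(\zeta)|}{|\zeta|}\le
\int|\dbar\phi|\cdot\sup_w\int_{|\zeta|\le12}
\frac{|w(w-1)|^{1/2}}{|\zeta|^{3/2}|\zeta-1|^{1/2}|\zeta-w|}.$$
The supremum is finite.  Since $\epsilon n^2\le1$, this proves
(\ref{hardy}).

Take a smooth partition of unity $\{\theta_k\}_{k\ge1}$ on $\C-S$,
subordinate to discs $\Delta_k=\Delta(z_k,\epsilon r(z_k))$ of bounded
overlap, with $|\nabla\theta_k|\lesssim1/(\epsilon r)$.  Replace all the
$\theta_k$ for which $\Delta_k\subset U$ by their sum $\theta_0$.  For
each remaining $k$, the set $\Delta_k-E$ lies in $Z$ and has convex
components, so it carries a solution bounded by $C$, by Carleson's
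theorem.  Now let $\psi$ be any function in $C_c^\infty(\O,\C^m)$.
Applying (\ref{easy}) to each $\theta_k\psi$ and then using
(\ref{hardy}), we get
$$|\ell(\psi)|\lesssim M\sum_k\int|\dbar(\theta_k\phi)|
\lesssim M\int|\dbar\phi|.$$
By Lemma~\ref{dual}, this time with $U=\O$, there is a solution on $\O$
bounded by $CM$.  This completes the proof of our first theorem.

\begin{thm}
\label{main}
For each $m$ and $\delta$ there is a constant $C$ with the following
property.  If $\O$ is an $n$-connected domain in the plane and
$f_1,\dots,f_m$ are holomorphic functions satisfying (\ref{data}), then
there are holomorphic functions $g_1,\dots,g_m$ on $\O$ such that
$$\sum_{i=1}^mf_ig_i=1\qquad\text{and}\qquad
|g_i|\le\exp\left(C(1+\log^*n)^3\right).$$
\end{thm}

\section{The general case}
\label{sec6}
Now let $\O$ be any bounded domain, scaled to have diameter one.  We
follow the same plan, but let the degree of the polynomials increase as
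the squares shrink.  Let $\psi$ and $\mu$ be as in Lemma~\ref{dual},
with $U=\O$, $h=d/2$, and a function $M$ to be chosen.  We always have
$\sigma_j\lesssim\|\mu\|$.  For $j\le0$ we have
$\sigma_j\lesssim2^j\|\mu\|$, because $\dbar\Psi$ has integral zero and
is supported in $\O$.

Put $T_0=1$ and $T_k=2^{T_{k-1}}$.  Stage $0$ consists of the levels
$j\le0$, and stage $k\ge1$ of the levels $T_{k-1}\le j<T_k$.  The first
level of stage $k\ge1$ thus has $2^{-j}=1/T_k$.  For the squares of
stage $k$, use the polynomials of Lemma~\ref{values} with $T=T_k^2$.
Their degrees are at most $C(k+1)$, and the sum of $e_Q$ over the stage
is at most $C^{k+1}\mu_k$, where
$$\mu_k=\int\min\left(1,\frac1{T_k\,d}\right)^{1/2}d\mu.$$
(The term containing the $\sigma_j$ is absorbed because
$\|\mu\|/T_k\le\mu_k$.)  For a square $Q$ at the first level of stage
$k\ge1$, property (i) and Cauchy's estimate give
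$W_Q\le C^{k+1}\min(1,1/(T_kd))$ on $Q\cap\O$.  Hence the sum of
$\int\varphi_oW_o|\dbar\phi|$ over the vertices $o$ of that level is
also at most $C^{k+1}\mu_k$.  The same bound holds trivially for $k=0$
at any starting level $j_0\le0$.

Choose cuts of a fixed width at level $j_0$, and use Lemma~\ref{cuts}
to pass from the first level of each stage to the first level of the
next.  The width $\rho_k$ obtained after stage $k$ satisfies
$\log(1/\rho_k)\lesssim(k+1)^3$.  The change in $S^j$ across stage $k$
is therefore at most $\exp(C(k+1)^4)\mu_k$.  Since
$2^{-T_k}/\rho_k\to0$, we may use (\ref{bottom}) at level $T_k$ for
large $k$.  Letting $j_0\to-\infty$ in (\ref{top}), we obtain
$$|\ell(\psi)|\le\sum_{k\ge0}\exp(C(k+1)^4)\,\mu_k.$$
For a given value of $d$, the indices with $T_k\le d^{-2}$ satisfy
$k\lesssim L(1/d)$.  For the other indices the integrand in $\mu_k$ is
at most $T_k^{-1/4}$, and these terms have a bounded sum.  Thus
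$$|\ell(\psi)|\le\int\exp\left(CL(1/d)^4\right)d\mu.$$
This contradicts Lemma~\ref{dual} if $M$ is a continuous function
exceeding a sufficiently large multiple of the integrand.  Such an $M$
can be found below $\exp(C'L(1/d)^4)$ for a larger constant $C'$, and we
have our second theorem.

\begin{thm}
\label{general}
For each $m$ and $\delta$ there is a constant $C$ with the following
property.  If $\O$ is any bounded domain in the plane and
$f_1,\dots,f_m$ are holomorphic functions satisfying (\ref{data}), then
there are holomorphic functions $g_1,\dots,g_m$ on $\O$ such that
$\sum f_ig_i=1$ and
$$|g_i(z)|\le\exp\left(C\Big(1+\log^*
\frac{\operatorname{diam}\O}{\operatorname{dist}(z,b\O)}\Big)^4\right)
\qquad\text{for }z\in\O.$$
\end{thm}

The growth in both theorems has a single source, the logarithm in
(\ref{key}).  It appears when several values of $f_i$ occur in one disc
with weights of very different sizes, and it forces the rank $R$ to
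increase.  I have made no attempt to optimize the exponents $3$ and $4$.
It would be more interesting to know whether $\log^*n$ is the right
quantity to appear in Theorem~\ref{main}, or whether a still slower
function will do.  One may also ask how the best bound on a finite
Riemann surface depends on the genus and on the number of boundary
curves separately.

\end{document}
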